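# Polish groups whose nontrivial Banach representations all contain ℓ₁

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a monothetic Polish group with no nontrivial continuous representation on any Banach space not containing $\ell_1$. We prove the same for $\mathrm{Homeo}_0(M)$, where $M$ is any closed connected manifold of dimension at least two, for the homeomorphism group of the Hilbert cube, and for the isometry groups of the Urysohn space and sphere. Every tame function on these groups is constant, which answers a question of Glasner and Megrelishvili. We also separate each level of the hierarchy superreflexive ⊂ reflexive ⊂ Asplund ⊂ Rosenthal ⊂ Banach from the next by a monothetic group that is representable at the higher level and has only trivial representations at the lower one.

## 1. Introduction

Banach spaces are real. A *representation* of a topological group $G$ on a Banach space $V$ is a homomorphism $\pi:G\to GL(V)$ with norm-continuous orbit maps. For a class $\mathcal K$ of Banach spaces, we call $G$

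* *$\mathcal K$-representable* if it embeds topologically in the linear isometry group of some $V\in\mathcal K$, with the strong operator topology;
* *$\mathcal K$-trivial* if every representation of $G$ on a space in $\mathcal K$, isometric or not, is trivial.

A *Rosenthal space* is a Banach space with no subspace isomorphic to $\ell_1$. Equivalently, every bounded sequence in it has a weakly Cauchy subsequence [Ro]. We write
$$\mathcal K_1\subset\mathcal K_2\subset\mathcal K_3\subset\mathcal K_4\subset\mathcal K_5$$
for the classes of superreflexive, reflexive, Asplund, Rosenthal and all Banach spaces. Every topological group is $\mathcal K_5$-representable (Teleman; see [GM08, Fact 6.8]). The matrix coefficients of isometric representations in $\mathcal K_2$, $\mathcal K_3$ and $\mathcal K_4$ are, respectively, the weakly almost periodic, Asplund and tame functions [Me03, GM12].

### Previous results

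Megrelishvili [Me01] proved that the group $H_+[0,1]$ of increasing homeomorphisms of the interval has no nontrivial isometric representation on a reflexive space. Pestov [Pe] deduced the same for the isometry group of the Urysohn sphere $\mathbb U_1$. Glasner and Megrelishvili [GM08] extended both results to Asplund spaces. However, $H_+[0,1]$ and $H_+(S^1)$ are Rosenthal representable [GM13, GM14].

It remained open whether every Polish group is Rosenthal representable. In [GM18, Question 7.6] Glasner and Megrelishvili ask whether every Polish group embeds in its universal tame compactification, and propose $\mathrm{Homeo}([0,1]^{\mathbb N})$ as a possible counterexample. The closest result is due to Ibarlucía [Ib]: a tame function on $\mathrm{Iso}(\mathbb U_1)$ is constant if it is also left uniformly continuous.

For abelian groups less was known. The method of [GM08] does not apply to them, because it uses the difference between the left and right uniformities. There are abelian groups with no nontrivial Hilbert space representations [Ba], and Glasner and Weiss [GW] showed that such a group can be monothetic and reflexively representable. Codenotti and Lupini [CL] recently proved that Niemiec's universal abelian groups $\mathbb G_r(N)$ have no nontrivial Hilbert space representations. The additive groups of $c_0$ and of Tsirelson's space are not reflexively representable [FG, BBF], but their characters separate points. To my knowledge, no nontrivial reflexively trivial abelian group was known.

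### New results

A group is *monothetic* if it has a dense cyclic subgroup.

**Theorem A.** *For each $\nu\in\{1,2,3,4\}$ there is a nontrivial connected monothetic Polish group that is $\mathcal K_{\nu+1}$-representable and $\mathcal K_\nu$-trivial. Moreover, every abelian Polish group is a closed subgroup of a connected monothetic Rosenthal-trivial Polish group.*

**Theorem B.** *The following groups are Rosenthal-trivial:*

1. *the identity component $\mathrm{Homeo}_0(M)$, for every closed connected manifold $M$ with $\dim M\ge2$;*
2. *$\mathrm{Homeo}([0,1]^{\mathbb N})$ and the isometry groups of the Urysohn space $\mathbb U$ and sphere $\mathbb U_1$;*
3. *the groups $\mathbb G_r(N)$, for $r\in\{1,\infty\}$ and $N\in\{0,2,3,\dots\}$.*

By [GM12, Theorem 6.12], every tame function on a Rosenthal-trivial group is constant. Its universal tame compactification is therefore a point, and it acts trivially on every tame flow. This answers [GM18, Question 7.6] negatively, both for the proposed group and for abelian groups.

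The case $\nu=2$ of Theorem A solves [GM08, Problem 6.11(1)], which asks for an Asplund representable group that is not reflexively representable. Theorem A also answers the reflexive and Asplund parts of [GM08, Question 10.5(1)], which asks for trivial groups not containing $H_+[0,1]$.

The space $\ell_1$ cannot be replaced in these results by any space without the Schur property. Indeed, a Polish group with a compatible left-invariant metric $d$ is representable on the Arens–Eells space of $(G,\sqrt d)$, which has the Schur property [Ka].

### Method

We construct groups in which long sums indexed by a tournament are close to $0$ along forward chains, and close to a prescribed element $g$ along backward chains. A forward and a backward chain agree in at most one position, and this makes the construction consistent. Weak compactness then forces $g$ to act trivially. The four levels of Theorem A come from finite linear orders, $(\mathbb N,<)$, $(\mathbb Q,<)$ and the random tournament.

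Interchanging iterated limits and passing to $\ell_1$-sums are ideas from the theory of stable Banach spaces [KM, Ra]. Dividing by a discrete subgroup while retaining local properties follows [Ba, GW]. Transferring triviality to a larger simple group is Pestov's observation [Pe].

We use two elementary facts throughout. A representation of a metrizable group is bounded on some neighbourhood of the identity, by the uniform boundedness principle. For a separable group it suffices to test $\mathcal K_\nu$-triviality on separable spaces, since each vector lies in a separable closed invariant subspace.

## 2. Tournaments and products of operators

A *tournament* is a set $T$ with an irreflexive relation $\to$ such that, for $s\ne t$, exactly one of $s\to t$ and $t\to s$ holds. Linear orders are tournaments. For $k\ge2$, a tuple $\mathbf t\in T^k$ is *forward* if $t_i\to t_j$ for all $i<j$, and *backward* if $t_j\to t_i$ for all $i<j$.

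Fix a tournament $T_{\rm rand}$ on $\mathbb N\times\mathbb N$ with the following property. For every $j$ and all disjoint finite sets $F,F'$, infinitely many $t\in\{j\}\times\mathbb N$ satisfy $s\to t$ for all $s\in F$ and $t\to s$ for all $s\in F'$. Orienting the edges by independent fair coins gives this property almost surely.

Given operators $A_{j,t}$ on $V$ ($1\le j\le k$, $t\in T$), a vector $v\in V$ and a functional $\varphi\in V^*$, put
$$\Phi(\mathbf t)=\varphi(A_{k,t_k}\cdots A_{1,t_1}v).$$

**Lemma 2.1.** *Suppose that the $A_{j,t}$ are uniformly bounded and that one of the following holds:*

*(a) $V$ is reflexive and $T=(\mathbb N,<)$;*

*(b) $V$ is a separable Asplund space and $T=(\mathbb Q,<)$;*

*(c) $V$ is a separable Rosenthal space and $T=T_{\rm rand}$.*

*Then the closures of $\{\Phi(\mathbf t):\mathbf t\text{ forward}\}$ and $\{\Phi(\mathbf t):\mathbf t\text{ backward}\}$ intersect.*

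*Proof.* (a) Fix a free ultrafilter on $\mathbb N$, and let $A_j$ be the weak operator limit of $A_{j,t}$ along it. Multiplication is separately continuous in the weak operator topology. Hence the iterated ultrafilter limit of $\Phi$, taken in any order, is $\varphi(A_k\cdots A_1v)$. The order $\lim_{t_1}\cdots\lim_{t_k}$ puts this number in the first closure, and the reverse order puts it in the second.

For (b) and (c), let $\mathcal B$ be the set of operators $P$ on $V^*$ with $\|P\|\le\sup\|A_{j,t}\|$. It is compact in the topology generated by the maps $P\mapsto(P\psi)(u)$, for $\psi\in V^*$ and $u\in V$. Suppose that $A_{j,t_{j,n}}^*$ converges in $\mathcal B$ to $P_j$ as $n\to\infty$, for each $j$. Evaluating the limits from the inside gives
$$\lim_{n_1}\cdots\lim_{n_k}\Phi(t_{1,n_1},\dots,t_{k,n_k})=(P_1\cdots P_k\varphi)(v).\tag{1}$$

(b) Here $V^*$ is separable, so $\mathcal B^k$ is a compact metrizable space. Fix a metric on it and put $a(t)=(A^*_{j,t})_{j\le k}$. Choose inductively somewhere dense sets $S_1\supset S_2\supset\cdots$ in $\mathbb Q$ and points $s_n<t_n$ of $S_n$ such that
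$$\operatorname{diam}a(S_n)\le1/n,\qquad S_{n+1}\subset(s_n,t_n).$$
This is possible because a somewhere dense set has two points between which it is dense, and every finite partition of such a set has a somewhere dense piece.

The sequence $(s_n)$ increases strictly, $(t_n)$ decreases strictly, and $a(s_n)$ and $a(t_n)$ have the same limit $(P_1,\dots,P_k)$. Apply (1) first with $t_{j,n}=s_n$ and then with $t_{j,n}=t_n$.

(c) By Rosenthal's theorem and diagonalization over a countable dense subset of $V$, every sequence of operators $A^*_{j,t}$ has a subsequence converging in $\mathcal B$. For $j=1,\dots,k$ in turn, we choose an injective sequence $(t_{j,n})_n$ in $\{j\}\times\mathbb N$ such that $A^*_{j,t_{j,n}}$ converges and the following holds. For each $i<j$ and each $m$, all sufficiently large $n$ satisfy
$$t_{i,m}\to t_{j,n}\quad\text{if $m$ is even},\qquad t_{j,n}\to t_{i,m}\quad\text{if $m$ is odd}.$$
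To do this, first choose the $n$-th term to satisfy these conditions for all $i<j$ and $m\le n$. Then pass to a convergent subsequence and reindex.

Computing (1) along even indices shows that its value lies in the first closure. Computing it along odd indices shows that it lies in the second. ∎

Put $k_n=(n+1)^2$ for $n\ge1$.

**Proposition 2.2.** *Let $\nu\in\{1,2,3,4\}$. There are countable tournaments $T_1,T_2,\dots$ such that, for every separable $V\in\mathcal K_\nu$, the following holds for all sufficiently large $n$:*

$(*)_n$ *If $\|A_{j,t}\|\le n$ for $j\le k_n$ and $t\in T_n$, and $\|v\|,\|\varphi\|\le1$, then $|\Phi(\mathbf s)-\Phi(\mathbf t)|\le1/n$ for some forward $\mathbf s$ and some backward $\mathbf t$.*

*For $\nu=1$ the $T_n$ can be taken finite. For $\nu=2,3,4$ they can all be taken equal to $\mathbb N$, $\mathbb Q$, $T_{\rm rand}$ respectively.*

*Proof.* For $\nu\ge2$ this is Lemma 2.1. For $\nu=1$, let $\mathcal S_n$ be the class of spaces admitting a norm $|\cdot|$ with $\|x\|\le|x|\le n\|x\|$ and with modulus of convexity at least $(\varepsilon/2)^n/n$. By Pisier's renorming theorem [Pi], each superreflexive space belongs to $\mathcal S_n$ for all large $n$.

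We claim that for some $N$, property $(*)_n$ holds throughout $\mathcal S_n$ with $T_n=(\{0,\dots,N\},<)$. Otherwise, choose a counterexample for every $N$, put $A_{j,t}=0$ for $t>N$, and take a nonprincipal ultraproduct. The resulting space has an equivalent uniformly convex norm, so it is reflexive. On it, $|\Phi(\mathbf s)-\Phi(\mathbf t)|\ge1/n$ for all forward $\mathbf s$ and backward $\mathbf t$ in $\mathbb N^{k_n}$. This contradicts Lemma 2.1(a). ∎

Fix $\nu$ and these tournaments. A *norm* on an abelian group is the distance to $0$ in an invariant metric. An *$n$-frame* for an element $g$ of a normed abelian group is a family $(x_{j,t})_{j\le k_n,\,t\in T_n}$ with $\|x_{j,t}\|\le1/n$ and
$$\Big\|\sum_jx_{j,t_j}\Big\|\le\frac1n\quad(\mathbf t\text{ forward}),\qquad \Big\|\sum_jx_{j,t_j}-g\Big\|\le\frac1n\quad(\mathbf t\text{ backward}).$$

**Corollary 2.3.** *If an element $g$ of a separable normed abelian group has $n$-frames for infinitely many $n$, then $\pi(g)=I$ for every representation $\pi$ on a space $V\in\mathcal K_\nu$.*

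*Proof.* We may assume that $V$ is separable. Let $\|v\|,\|\varphi\|\le1$. For large $n$, the operators $A_{j,t}=\pi(x_{j,t})$ given by an $n$-frame have norm at most $n$. By $(*)_n$ there are group elements $x,y$ of norm at most $1/n$ with
$$|\varphi(\pi(x)v)-\varphi(\pi(g)\pi(y)v)|\le1/n.$$
Letting $n\to\infty$ gives $\varphi(v)=\varphi(\pi(g)v)$. ∎

## 3. Construction of the monothetic groups

### Adding one frame

Let $D_n$ be the free abelian group with basis $e_{j,t}$, where $j\le k_n$ and $t\in T_n$. For a tuple $\mathbf t$ put $e_{\mathbf t}=\sum_je_{j,t_j}$. Let $W_n$ consist of the basis vectors and all $e_{\mathbf t}$ with $\mathbf t$ forward or backward. Define $\sigma:W_n\to\{0,1\}$ by letting $\sigma(w)=1$ exactly when $w=e_{\mathbf t}$ with $\mathbf t$ backward.

**Lemma 3.1.** *If $F\subset W_n$ has at most $2n$ elements, then some homomorphism $D_n\to\mathbb Z$ agrees with $\sigma$ on $F$.*

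*Proof.* A forward and a backward tuple agree in at most one position, since agreement in two positions would orient an edge both ways.

Call a position $j$ bad if $F$ contains a basis vector $e_{j,t}$, or if a forward and a backward tuple represented in $F$ agree at $j$. There are at most $2n+n^2<k_n$ bad positions. Choose a position $j$ that is not bad. Send $e_{j,t}$ to $1$ if $t$ is the $j$-th entry of a backward tuple represented in $F$, and send all other basis vectors to $0$. ∎

Let $C$ be a normed abelian group and let $c\in C$. Define $E_n(C,c)$ to be $C\oplus D_n$, with
$$\|(x,d)\|=\inf\Big\{\Big\|x+\sum_wm_w\sigma(w)c\Big\|+\frac1n\sum_w|m_w|\ :\ d=\sum_{w\in W_n}m_ww\Big\}.\tag{2}$$
The sums are finite, with integer coefficients. This function is symmetric and subadditive, and it is at least $1/n$ when $d\ne0$.

By Lemma 3.1, every relation $\sum m_ww=0$ with $\sum|m_w|\le2n$ satisfies $\sum m_w\sigma(w)=0$. Therefore
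$$\min(2,\|x\|)\le\|(x,0)\|\le\|x\|.\tag{3}$$
In particular, (2) is a norm. Since $\|(-\sigma(w)c,w)\|\le1/n$ for every $w\in W_n$, the elements $(0,e_{j,t})$ form an $n$-frame for $(c,0)$.

If $NC=0$, the same construction and proof work with $D_n/ND_n$ in place of $D_n$.

### Adding frames for a dense set of elements

Let $B_0$ be an abelian Polish group with a compatible norm, which is necessarily complete. For $n\ge1$ put $B_n=E_n(\mathbb R,1)$ and $z_n=(1,0)\in B_n$, and write $rz_n=(r,0)$. Form the algebraic direct sum
$$H=\bigoplus_{n\ge0}B_n,\qquad\|h\|=\sum_n\|h_n\|.$$
Choose a countable dense subgroup $H'$ of $H$. Choose elements
$$g_n\in H'\cap(B_0\oplus\dots\oplus B_{n-1})\qquad(n\ge1)$$
so that every element of $H'$ occurs infinitely often. Let $\Gamma$ be the subgroup generated by all $z_n-g_n$.

The last nonzero coordinate of a nonzero $\gamma\in\Gamma$ has the form $mz_n$, with $n\ge1$ and $m\in\mathbb Z\setminus\{0\}$. By (3),
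$$\|b+\gamma\|\ge1\qquad(b\in B_0,\ 0\ne\gamma\in\Gamma).\tag{4}$$
Write $\bar h=h+\Gamma$ and $\|\bar h\|=\inf_{\gamma\in\Gamma}\|h+\gamma\|$. By (4),
$$\|\bar h\|=\|h\|\qquad\text{whenever }\|h\|\le\tfrac12.\tag{5}$$
So $H/\Gamma$ is a separable normed group. Let $G$ be its completion.

**Proposition 3.2.** *The Polish group $G$ is nontrivial, connected, monothetic and $\mathcal K_\nu$-trivial. It contains $B_0$ as a closed subgroup.*

*Proof.* By (3) and (5), the image of $z_1/2$ has norm $1/2$. By (4), the map $B_0\to G$ preserves $\min(1,\|\cdot\|)$, so it is a closed embedding.

Every element of the dense subgroup $\{\bar h:h\in H'\}$ equals $\bar z_n$ for infinitely many $n$. It therefore has $n$-frames for infinitely many $n$, and Corollary 2.3 shows that $G$ is $\mathcal K_\nu$-trivial. Each such element also lies on a path $r\mapsto\overline{rz_n}$ through $0$, so $G$ is connected.

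Let $O\subset G$ be nonempty and open. We show that the open set
$$\{u\in G:mu\in O\text{ for some }m\ge1\}$$
is dense. Choose $x\in H'$ with $\bar x\in O$. Given $a\in H'$ and $m\ge1$, choose $n$ with $g_n=x-ma$. Then $u=\bar a+\overline{z_n/m}$ is within $1/m$ of $\bar a$, and $mu=\bar x$. This proves density. By Baire's theorem, applied to a countable base of sets $O$, some element generates a dense subgroup. ∎

This proves Theorem A for $\nu=4$, including its last assertion.

## 4. Representability at the next level

Now let $\nu\in\{1,2,3\}$ and $B_0=0$. We show that $G$ is $\mathcal K_{\nu+1}$-representable.

A *kernel* is a bounded function $\kappa:X\times Y\to\mathbb R$. Let $S(\kappa)$ be the pointwise closure of $\{\kappa(\cdot,y):y\in Y\}$ in $\mathbb R^X$. Call $\kappa$ *good* if it satisfies the condition corresponding to $\nu$:

* $\nu=1$: we have $\lim_m\lim_l\kappa(x_m,y_l)=\lim_l\lim_m\kappa(x_m,y_l)$ for all sequences, where the limits in $m$ and $l$ are taken along any two free ultrafilters;
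* $\nu=2$: the set $S(\kappa)$ is separable in the supremum norm;
* $\nu=3$: every sequence in $X$ has a subsequence along which every $q\in S(\kappa)$ converges.

We use the following known theorem.

**Representation theorem.** *Let $f$ be a bounded uniformly continuous function on an abelian topological group. If the kernel $f(x+y)$ is good, then $f(g)=\varphi(\pi(g)v)$ for some isometric representation $\pi$ on a space $V\in\mathcal K_{\nu+1}$, some $v\in V$ and some $\varphi\in V^*$.*

Indeed, in the three cases $f$ is weakly almost periodic by Grothendieck's criterion, Asplund by [GM08, Proposition 7.5], or tame by [Ib, Fact 3.3]. The representation is then provided by [Me03, Theorems 5.1 and 7.17] or [GM12, Theorem 6.12].

Goodness has three permanence properties.

* A kernel depending on only one variable is good.
* If $\kappa$ is good, so is $\kappa(\alpha(x),\beta(y))$, for arbitrary maps $\alpha,\beta$.
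* If $\kappa_1,\dots,\kappa_m$ are good and $\Psi:\mathbb R^m\to\mathbb R$ is continuous, then $\Psi(\kappa_1,\dots,\kappa_m)$ is good.

For $\nu=1$ these are immediate. For $\nu=2,3$, compactness shows that the pointwise limits in the last two cases have the form $q\circ\alpha$ with $q\in S(\kappa)$, or $\Psi(q_1,\dots,q_m)$ with $q_i\in S(\kappa_i)$. The properties follow.

**Step 1: word length.** Let $|d|$ be the word length on $D_n$ with respect to $W_n$. We claim that $|d+d'|$ is a good kernel on $\{d:|d|\le n\}^2$.

For $\nu=1$ the domain is finite, and the claim is clear. Otherwise $T_n$ is $\mathbb N$ or $\mathbb Q$. For each $d$ in the domain choose an expression as a signed sum of at most $n$ generators. Encode it by a label from a finite set, recording the signs and kinds of generators, together with a tuple of fixed length from $T_n$.

For fixed labels and $m\le2n$, the condition $|d+d'|\le m$ is first-order in $(T_n,<)$. It asserts that there are at most $m$ signed generators with sum $d+d'$, and equality of two such formal sums depends only on their labels and on equalities between their entries.

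The structures $(\mathbb Q,<)$ and $(\mathbb N,<,0,\text{successor})$ have quantifier elimination. So our condition is a Boolean combination of conditions involving only one of the two codes, and conditions
$$s+c<t\qquad\text{or}\qquad s+c>t.$$
Here $s$ is an entry of the code of $d$, $t$ is an entry of the code of $d'$, and $c$ is a fixed integer, equal to $0$ in the case of $\mathbb Q$.

The indicator kernel of each displayed condition is good. Indeed, its pointwise limits are monotone $\{0,1\}$-valued functions of $s$. On $\mathbb N$ there are only countably many such functions. On $\mathbb Q$, every sequence has a monotone subsequence, along which they all converge. The claim now follows from the permanence properties.

**Step 2: one summand.** We claim that $\|a+b\|$ is good on the open ball of radius $1/4$ in $B_n$.

For $|d|\le n$ define $\sigma(d)=\sum m_w\sigma(w)$, using any expression $d=\sum m_ww$ with $\sum|m_w|\le n$. This is well defined by Lemma 3.1. By (2),
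$$\|(r,d)\|=|r+\sigma(d)|+|d|/n\qquad\text{whenever }\|(r,d)\|<1.$$
If $a=(r,d)$ and $b=(r',d')$ have norm less than $1/4$, then $|d|,|d'|<n/4$. Hence $\sigma(d+d')=\sigma(d)+\sigma(d')$, and
$$\|a+b\|=\big|(r+\sigma(d))+(r'+\sigma(d'))\big|+|d+d'|/n.$$
This kernel is good by Step 1 and the permanence properties.

**Step 3: the direct sum.** Let $U_H$ be the open ball of radius $1/4$ in $H$. On $U_H\times U_H$ put
$$\Delta_n(a,b)=\|a_n\|+\|b_n\|-\|a_n+b_n\|,\qquad\Delta=\sum_n\Delta_n.$$
Each $\Delta_n$ is good by Step 2, and
$$0\le\Delta_n(a,b)\le2\min(\|a_n\|,\|b_n\|).$$
We claim that $\Delta$ is good.

Let $q$ be the limit of $\Delta(\cdot,b)$ along an ultrafilter on $U_H$. Along the same ultrafilter put $q_n=\lim_b\Delta_n(\cdot,b)$ and $\beta_n=\lim_b\|b_n\|$. Each $a\in U_H$ has finite support, so $q(a)=\sum_nq_n(a)$. Moreover $0\le q_n\le2\beta_n$ and $\sum\beta_n\le1/4$. Thus the series $q=\sum q_n$ converges uniformly.

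Consequently $S(\Delta)$ lies in the uniformly closed linear span of $\bigcup_nS(\Delta_n)$. This proves the claim for $\nu=2$, and a diagonal argument proves it for $\nu=3$. For $\nu=1$, uniform convergence gives
$$\lim_a\lim_b\Delta=\sum_n\lim_a\lim_b\Delta_n.$$
By symmetry the same identity holds for the other order of limits, and the two right-hand sides agree.

It follows that $\|a+b\|=\|a\|+\|b\|-\Delta(a,b)$ is good on $U_H\times U_H$.

**Step 4: the group $G$.** The image of $U_H$ is dense in the open ball $U$ of radius $1/4$ in $G$. By (5), the kernel $\|x+y\|$ is good on this image. It is then good on $U\times U$. To see this, note that the kernel and all its pointwise limits are $1$-Lipschitz. So restriction to the dense subset preserves supremum distances, and the $m$-th term of any sequence may be replaced by a point of the dense subset within $1/m$.

Put $\delta=1/12$ and
$$f(x)=\max(0,\delta-\|x\|).$$
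Let $\kappa(x,y)=f(x+y)$ on $G\times G$. Its restriction $\kappa_U$ to $U\times U$ is good. The set $S(\kappa)$ is translation invariant and consists of $1$-Lipschitz functions. By the triangle inequality, each $q\in S(\kappa)$ has two properties:

(i) If $q(x)\ne0$ and $q(x')\ne0$, then $\|x-x'\|<2\delta$.

(ii) If $q(x)\ne0$ for some $x$ with $\|x\|<2\delta$, then $q$ is a pointwise limit of functions $f(\cdot+y)$ with $\|y\|<3\delta$. Hence $q|_U\in S(\kappa_U)$.

We deduce that $\kappa$ is good.

For $\nu=1$, suppose that one of the two iterated limits is nonzero. By symmetry we may assume that $\lim_mq(x_m)\ne0$, where $q=\lim_lf(\cdot+y_l)$. Choose $m_0$ with $q(x_{m_0})\ne0$, and replace $x_m,y_l$ by $x_m-x_{m_0},y_l+x_{m_0}$. Then $\|x_m\|<2\delta$ and $\|y_l\|<\delta$ on sets belonging to the respective ultrafilters. The two limits agree because $\kappa_U$ is good.

For $\nu=2$, properties (i) and (ii) show that $\{q\in S(\kappa):q(0)\ne0\}$ is norm separable. Its translates by a countable dense subgroup of $G$ cover $S(\kappa)\setminus\{0\}$.

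For $\nu=3$, let $(x_m)$ be a sequence in $G$. If every $q\in S(\kappa)$ is eventually zero along it, we are done. Otherwise, by (i), we may pass to a subsequence and translate so that $\|x_m\|<2\delta$ for all $m$. By (ii), every $q\in S(\kappa)$ either vanishes on this subsequence or restricts to a member of $S(\kappa_U)$. Goodness of $\kappa_U$ supplies the required further subsequence.

By the representation theorem, $f$ is a matrix coefficient of an isometric representation $\pi$ on a space in $\mathcal K_{\nu+1}$. If a net $\pi(g_\alpha)$ converges strongly to $I$, then $f(g_\alpha)\to f(0)=\delta$, so $g_\alpha\to0$. Thus $\pi$ is a topological embedding. This completes the proof of Theorem A. ∎

## 5. Homeomorphism groups of manifolds

This section is independent of Sections 2–4. Let
$$E=\{a\in C[0,1]:a(0)=a(1)=0\},$$
regarded as an additive group with the supremum norm. A representation of $E$ is bounded on some ball, and hence on every bounded set.

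**Lemma 5.1.** *Let $\pi$ be a representation of $E$ on a Rosenthal space $V$. If $(b_n)$ is a bounded sequence in $E$ with $b_nb_l=0$ for $n\ne l$, then $\pi(b_n)\to I$ in the weak operator topology.*

*Proof.* Fix $v\in V$, $\varphi\in V^*$ with $\|\varphi\|\le1$, and $\varepsilon>0$. Put $K=\sup_n\|\pi(b_n)\|$. Choose $m$ such that $\|\pi(b)v-v\|\le\varepsilon$ whenever $\|b\|\le\sup_n\|b_n\|/m$, and put $S_n=\pi(b_n/m)$.

Give $\Omega=\{0,1\}^{\mathbb N}$ the fair coin-tossing measure. Let
$$R_N(\omega)=\prod_{l\le N}S_l^{\omega_l},$$
and let $R_{N,n}(\omega)$ be the same product with the factor $l=n$ omitted. Since the $b_l$ are disjoint, these operators are uniformly bounded and move $v$ by at most $\varepsilon$.

Take all limits in $N$ along a fixed free ultrafilter. Define a bounded operator $J:V\to L^\infty(\Omega)$ by
$$Ju=\text{weak}^*\text{-}\lim_N\varphi(R_N(\cdot)u).$$
The inclusion $L^\infty\to L^1$ sends weakly Cauchy sequences to norm convergent ones. (Represent $L^\infty$ as the continuous functions on its spectrum and use dominated convergence.) As $V$ is Rosenthal, $J$ is compact as an operator into $L^1$. The Rademacher functions $r_n(\omega)=2\omega_n-1$ are bounded and weak$^*$ null, so
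$$\int r_nJu_n\longrightarrow0\qquad\text{for every bounded sequence }(u_n)\text{ in }V.\tag{6}$$

For $0\le j\le m$ put
$$d_j(n)=\lim_N\int\varphi\big(S_n^jR_{N,n}(\omega)v\big)\,d\omega.$$
Integrating first in $\omega_n$ gives
$$d_{j+1}(n)-d_j(n)=2\int r_nJ(S_n^jv)\qquad(0\le j<m).$$
By (6), $d_m(n)-d_0(n)\to0$. On the other hand,
$$|d_0(n)-\varphi(v)|\le\varepsilon,\qquad|d_m(n)-\varphi(\pi(b_n)v)|\le K\varepsilon.$$
Since $\varepsilon$ was arbitrary, the lemma follows. ∎

Let $L=E\rtimes H_+[0,1]$, with $c^{-1}ac=a\circ c$ for $a\in E$ and $c\in H_+[0,1]$. This is a connected Polish group.

**Proposition 5.2.** *Every representation $\pi$ of $L$ on a Rosenthal space $V$ is trivial on $E$.*

*Proof.* By density it suffices to consider $a\in E$ vanishing near $0$ and $1$. Fix $v\in V$ and $\varphi\in V^*$ with $\|\varphi\|\le1$. We must show that
$$\alpha_0=\varphi(v)\qquad\text{and}\qquad\alpha_1=\varphi(\pi(a)v)$$
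are equal. Put $K=\sup\{\|\pi(b)\|:b\in E,\ \|b\|\le\|a\|\}$ and fix $\varepsilon>0$.

Let $\mathcal N_p=\{c\in H_+[0,1]:\|c-\mathrm{id}\|_\infty\le2/p\}$. Choose an integer $p\ge2$ so large that:

* $a$ vanishes outside $[1/p,1-1/p]$;
* the operators $\pi(c^{-1})$, for $c\in\mathcal N_p$, are uniformly bounded and move $v$ by at most $\varepsilon$;
* $\|\pi(b)v-v\|\le\varepsilon$ whenever $b\in E$ and $\|b\|\le\|a\circ c-a\|$ for some $c\in\mathcal N_p$.

The open sets
$$O_l=\bigcup_{i=0}^{p-1}\Big(\frac{i+2^{-l-1}}p,\frac{i+2^{-l}}p\Big),\qquad l\ge1,$$
are pairwise disjoint. For one of them, say $O$, we have
$$|\varphi(\pi(sa+b)v)-\alpha_s|\le\varepsilon\tag{7}$$
for $s\in\{0,1\}$ and all $b\in E$ that vanish off $O$ and satisfy $\|b\|\le\|a\|$. Otherwise a violating function $b_l$ for each $l$ would contradict Lemma 5.1, applied to the vectors $v$ and $\pi(a)v$.

Choose points $y_0<\dots<y_{p-1}$, one in each component of $O$. For $0\le i\le p-2$, the set $I_i=[y_i,y_{i+1}]\setminus O$ is a compact interval inside $(y_i,y_{i+1})$. These intervals cover $\{a\ne0\}\setminus O$.

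Inside each $(y_i,y_{i+1})$ choose nondegenerate closed intervals $J_{i,\tau}$, indexed by finite binary words $\tau$, such that $J_{i,\tau0}$ and $J_{i,\tau1}$ are disjoint subintervals of $J_{i,\tau}$. Choose continuous functions $\rho_n:[0,1]\to[0,1]$ with $\rho_n=\tau_n$ on $J_{i,\tau}$, for every $i$ and every word $\tau$ of length $n$. Put $h_n=a\rho_n\in E$.

Let $\tau$ be a word of length $N$. Choose $c\in H_+[0,1]$ that fixes all $y_i$ and maps each $I_i$ onto $J_{i,\tau}$. Then $c\in\mathcal N_p$. For $n\le N$ write
$$h_n\circ c=\tau_na+b+b',\qquad b=a\,(\rho_n\circ c-\tau_n),\qquad b'=(a\circ c-a)(\rho_n\circ c).$$
Here $b$ vanishes off $O$, and $\|b'\|\le\|a\circ c-a\|$. The functions $b$, $\tau_na+b$ and $h_n\circ c$ all have norm at most $\|a\|$.

The functional $\psi_\tau=\varphi\circ\pi(c^{-1})$ satisfies
$$\psi_\tau(\pi(h_n)v)=\varphi\big(\pi(h_n\circ c)\pi(c^{-1})v\big).$$
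Removing $\pi(c^{-1})$ and then $b'$ from the right side changes it by at most $K\varepsilon$ each time. Together with (7), this gives
$$|\psi_\tau(\pi(h_n)v)-\alpha_{\tau_n}|\le(2K+1)\varepsilon\qquad(n\le N).\tag{8}$$

The $\psi_\tau$ are uniformly bounded. By weak$^*$ compactness, for every infinite binary sequence $\tau$ there is a functional satisfying (8) for all $n$. The bounded sequence $\pi(h_n)v$ has a weakly Cauchy subsequence. Choosing $\tau$ to alternate along that subsequence gives $|\alpha_0-\alpha_1|\le2(2K+1)\varepsilon$. Hence $\alpha_0=\alpha_1$. ∎

**Proof of Theorem B(1).** Let $d=\dim M\ge2$, and take a round shell $S^{d-1}\times[0,1]$ in a chart of $M$. Let $R_\theta$ be rotation of $S^{d-1}$ through the angle $\theta$ in the first two coordinates. Let $L$ act on the shell by
$$a\cdot(\xi,r)=(R_{a(r)}\xi,r),\qquad c\cdot(\xi,r)=(\xi,c(r)).$$
These maps fix the boundary of the shell. Extending them by the identity gives a continuous homomorphism $L\to\mathrm{Homeo}_0(M)$ that is nontrivial on $E$.

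By Proposition 5.2, every representation of $\mathrm{Homeo}_0(M)$ on a Rosenthal space has nontrivial kernel. The group $\mathrm{Homeo}_0(M)$ is simple [Fi, EK], so the representation is trivial. ∎

## 6. Universal groups

Write $Q=[0,1]^{\mathbb N}$. The following lemma is a routine consequence of classical results, and we include its proof for completeness.

**Lemma 6.1.** *The group $\mathrm{Homeo}(Q)$ has no closed normal subgroups other than itself and the trivial subgroup.*

*Proof.* The cube $Q$ is homogeneous, it is homeomorphic to the cone $(Q\times[0,1])/(Q\times\{1\})$, and homeomorphisms between its $Z$-sets extend to $Q$ [Ch]. By a theorem of Anderson (see [Wo]), $\mathrm{Homeo}(Q)$ is generated by the homeomorphisms that fix some nonempty open set pointwise.

Identify $Q$ with the cone, and let $t$ be the height. A proper closed set can be moved off the vertex, and then radially into any neighbourhood of the base. The base is a $Z$-set, and every nonempty open set contains a $Z$-set homeomorphic to it. Hence every proper closed set can be moved into every nonempty open set.

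Let $N$ be a nontrivial closed normal subgroup. Choose $g\in N$ and a nonempty open set $O$ with $gO\cap O=\emptyset$. If $a$ and $b$ are supported in $O$, then $gag^{-1}$ commutes with $b$, so $a$ and $b$ commute modulo $N$. By the preceding paragraph, the same holds whenever $a$ and $b$ are supported in a common proper closed set.

Suppose that $h$ fixes a nonempty open set pointwise. After conjugation, its support is a compact subset of $\{t>1/2\}$. Let $k$ be a radial homeomorphism that fixes $\{t\le1/2\}$ and raises every height in $(1/2,1)$. Then $h\equiv k^nhk^{-n}$ modulo $N$, and $k^nhk^{-n}\to\mathrm{id}$. So $h\in N$, and Anderson's theorem finishes the proof. ∎

**Proof of Theorem B(2).** Let $G$ be a nontrivial Rosenthal-trivial Polish group, given by Theorem A. Both $\mathrm{Homeo}(Q)$ and $\mathrm{Iso}(\mathbb U_1)$ contain every Polish group [Us86, Us08]. Both are topologically simple, by Lemma 6.1 and [Us08]. The kernel of a representation of either group on a Rosenthal space is closed, normal and contains a copy of $G$. It is therefore the whole group.

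For $\mathrm{Iso}(\mathbb U)$, let $G$ act continuously and nontrivially by linear isometries on a separable Banach space $X$. By [Us90], this action extends to a continuous isometric action on $\mathbb U$, for a suitable isometric embedding $X\subset\mathbb U$. A nontrivial linear isometry has unbounded displacement. So the kernel of any representation of $\mathrm{Iso}(\mathbb U)$ on a Rosenthal space contains an isometry of unbounded displacement. Every such isometry normally generates $\mathrm{Iso}(\mathbb U)$ [TZ]. ∎

**Proof of Theorem B(3).** We use two properties of the separable complete normed abelian group $\mathbb G=\mathbb G_r(N)$, from [Ni, Theorems 1.1 and 1.2(a)].

* Its torsion elements are dense.
* Let $B$ be a separable abelian group with a bounded norm, at most $1$ if $r=1$, and with $NB=0$. Then every isometric homomorphism from a finite subgroup of $B$ into $\mathbb G$ extends to an isometric homomorphism $B\to\mathbb G$.

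Take $\nu=4$. Let $g\in\mathbb G$ generate a finite subgroup $C$, and put $R=\max(1,\max_{x\in C}\|x\|)$. Give $C$ the norm $\|\cdot\|/R$ and form $E_n(C,g)$, using $D_n/ND_n$. Truncate the resulting norm at $1$ and multiply it by $R$. By (3), this gives a group $B$ as above that contains $C$ isometrically with its original norm.

Extend the inclusion $C\subset\mathbb G$ isometrically to $B$. It follows that $g$ has an $n$-frame in $(\mathbb G,\|\cdot\|/R)$ for every $n$. By Corollary 2.3, $g$ acts trivially in every representation on a Rosenthal space. Since torsion elements are dense, $\mathbb G$ is Rosenthal-trivial. ∎
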